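\documentclass[11pt,a4paper]{article}
\usepackage[left=30mm,right=30mm,top=25mm,bottom=30mm]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{mathpazo}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Hyp}{{\mathbb H}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\T}{{\mathcal T}}
\newcommand{\RR}{{\mathcal R}}
\newcommand{\ML}{{\mathcal{ML}}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\PSL}{{\rm PSL}}
\newcommand{\SU}{{\rm SU}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\begin{document}

{\Large \bfseries Multicurve identities on closed and bordered hyperbolic surfaces}
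{\let\thefootnote\relax\footnotetext{{\em 2020 Mathematics Subject Classification:} Primary: 32G15, 57K20. Secondary: 14M35, 30F60, 60G50.\\
{\em Key words and phrases:} McShane identities, closed surfaces, multicurves, character varieties.}}

\vspace{0.5cm}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\bf Abstract.}
We prove McShane type identities with elementary terms for closed hyperbolic surfaces of every genus. In each integral homology class, the sum of $(-1)^{|m|}e^{-\ell(m)/2}$ over all oriented simple multicurves $m$ is zero, where $|m|$ is the number of curves and $\ell(m)$ is their total length. In genus two this contains the identity $\sum 1/(1+e^{\ell/2})=1/2$, taken over all ways of cutting the surface in half. Both are instances of one formula, valid with or without boundary, which attaches an identity to every $\SL_2(\C)$-representation that is dominated by the surface and has the same boundary traces. McShane's original identity corresponds to the quaternion representation.

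\vspace{1cm}

\section{Introduction}

McShane \cite{McShane} discovered that the simple closed geodesics of a hyperbolic torus with one cusp satisfy
\begin{equation}\label{eq:mcshane}
\sum_\gamma \frac{1}{1+e^{\ell(\gamma)}}=\frac12,
\end{equation}
whatever the metric. His identity was extended to surfaces with geodesic boundary by Mirzakhani \cite{Mirzakhani}, who derived her volume recursion from it, and by Tan--Wong--Zhang \cite{TWZ}. Parlier \cite{Parlier} then placed these identities, together with Basmajian's \cite{Basmajian}, in a common family indexed by sets of closed curves. In all of these results, a boundary curve or a horocycle is cut into gaps whose lengths are added up.

A closed surface has no such curve to cut, and much less is known about it. In genus two, McShane \cite{McShane2} and Tan--Wong--Zhang \cite{TWZ} found identities using the hyperelliptic involution. In arbitrary genus, Luo--Tan \cite{LuoTan} wrote the volume of the unit tangent bundle as a sum of dilogarithms attached to pairs of pants and one-holed tori, and Huang \cite{Huang} obtained an identity whose terms depend on an additional marked point. We refer to \cite{BridgemanTan} for a survey. As Parlier points out, the simplicity of \eqref{eq:mcshane} has not survived its generalizations. Our purpose is to show that \eqref{eq:mcshane} is a special case of an identity of comparable simplicity which needs no boundary at all. The sum is taken over multicurves, and the identity has a parameter, which is a second representation of the fundamental group.

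Let $\Sigma$ be a connected oriented surface of genus $g$ with $n\geq 0$ boundary components, such that $N=3g-3+n\geq 1$. Let $X$ be a hyperbolic structure on $\Sigma$ in which each boundary component is a closed geodesic or a cusp. A {\it curve} will be an unoriented simple closed geodesic in the interior of $X$, or its isotopy class. A {\it multicurve} is a formal sum $m=\sum m_\gamma\gamma$ of distinct disjoint curves with positive integer weights. The empty multicurve is allowed, and is denoted by $0$. We write
$$
|m|=\sum m_\gamma \quad\mbox{and}\quad \ell(m)=\ell_X(m)=\sum m_\gamma\,\ell_X(\gamma).
$$

Choose a lift $j:\pi_1(\Sigma)\to\SL_2(\R)$ of the holonomy of $X$, and let $\eps(\alpha)=\pm1$ be the sign of $\tr j(\alpha)$. Let $\RR$ be the set of representations $\rho:\pi_1(\Sigma)\to\SL_2(\C)$ which have the same trace as $j$ on each boundary component. If $\Sigma$ is closed, $\RR$ consists of all representations. For $\rho\in\RR$ put
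$$
T_m(\rho)=\prod_{\gamma\in m}\eps(\gamma)^{m_\gamma}\tr\rho(\gamma^{m_\gamma}),\qquad T_0=1.
$$
Let $\ell_\rho(\gamma)$ be the translation length of $\rho(\gamma)$ in $\Hyp^3$, that is, twice the logarithm of its spectral radius. We say that $\rho$ is {\it dominated} by $X$ if there is a $\theta<1$ such that $\ell_\rho(\gamma)\leq\theta\,\ell_X(\gamma)$ for all curves $\gamma$. Here is the general identity.

\begin{theorem}\label{thm:main}
If $\rho\in\RR$ is dominated by $X$, then
$$
\sum_m T_m(\rho)\,e^{-\ell_X(m)/2}=0,
$$
where the sum is over all multicurves and converges absolutely.
\end{theorem}

Summing over the weights turns this into
\begin{equation}\label{eq:simplices}
1+\sum_\sigma\ \prod_{\gamma\in\sigma}\left(\frac{2\sinh(\ell(\gamma)/2)}{2\cosh(\ell(\gamma)/2)-\eps(\gamma)\tr\rho(\gamma)}-1\right)=0,
\end{equation}
where $\sigma$ runs over the non-empty sets of disjoint curves. The group of the one cusped torus maps onto the quaternion group in $\SU(2)$, and for this representation \eqref{eq:simplices} is exactly \eqref{eq:mcshane}.

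There is a large supply of representations to use. Unitary ones are dominated by every $X$. On a closed surface, every representation which is not Fuchsian is dominated by some $X$, by work of Deroin--Tholozan \cite{DT} (see also \cite{GKW}). The diagonal unitary representations lead to a statement in which both $\rho$ and the lift have disappeared. An {\it oriented multicurve} is a multicurve with an orientation on each of its curves.

\begin{theorem}\label{thm:homology}
Let $X$ be a closed hyperbolic surface and $h\in H_1(X;\Z)$. Then
$$
\sum_{[m]=h}(-1)^{|m|}\,e^{-\ell(m)/2}=0,
$$
where the sum is over all oriented multicurves in the class $h$.
\end{theorem}

The identity for $h=0$ does not depend on a marking, and it can be written in terms of subsurfaces. By a {\it subsurface} we mean an embedded subsurface $S\neq\emptyset,X$ with geodesic boundary. It need not be connected, and it may contain cusps.

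\begin{theorem}\label{thm:chains}
Let $X$ be closed, or have as its boundary an even number of cusps. Then
$$
1+\sum_{r\geq1}\ \sum_{S_1\subsetneq\dots\subsetneq S_r}\ \prod_{i=1}^r\frac{1}{(-1)^{\chi(S_i)}e^{\ell(\partial S_i)/2}-1}=0,
$$
where the inner sum is over chains of subsurfaces. In particular, every closed surface of genus two satisfies
\begin{equation}\label{eq:genus2}
\sum_{\delta}\frac{1}{1+e^{\ell(\delta)/2}}+\sum_{\{\alpha,\beta,\gamma\}}\frac{1}{1+e^{(\ell(\alpha)+\ell(\beta)+\ell(\gamma))/2}}=\frac12,
\end{equation}
where $\delta$ runs over separating curves and $\{\alpha,\beta,\gamma\}$ over pants decompositions by non-separating curves.
\end{theorem}

Theorem \ref{thm:main} has a companion with non-negative terms, which provides one identity for each closed geodesic, simple or not. The functions $T_m$ form a basis of the algebra of trace functions on $\RR$, and we write $\langle F\rangle$ for the coefficient of $T_0$ in an element $F$ of this algebra. Put $t_\alpha(\rho)=\eps(\alpha)\tr\rho(\alpha)$.

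\begin{theorem}\label{thm:all}
Every closed geodesic $\alpha$ in the interior of $X$ satisfies
$$
2\cosh(\ell_X(\alpha)/2)=\sum_m\langle t_\alpha T_m\rangle\,e^{-\ell_X(m)/2}.
$$
The coefficients $\langle t_\alpha T_m\rangle$ are non-negative, and depend on $X$ only through its boundary lengths. They are integers if $X$ is closed or has only cusps.
\end{theorem}

The proofs do not use gaps. We choose a positive combination $f$ of trace functions which, as a function on Teichm\"uller space, has a critical point at $X$ with $f(X)=1$. We then expand its powers as $f^k=\sum a_k(m)T_m$. The number $a_k(m)e^{\ell_X(m)/2}$ turns out to be the probability that a centered random walk on a lattice of rank $2N$ is at a certain point at time $k$. It follows that
$$
a_k(m)\sim c\,k^{-N}e^{-\ell_X(m)/2}
$$
with $c$ independent of $m$. The series in Theorem \ref{thm:main} is then the limit of $k^Nf(\rho)^k/c$, and this is zero because $|f(\rho)|<1$.

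Several ingredients come from elsewhere. The $T_m$ are, up to sign, the bracelets basis studied by Fock--Goncharov \cite{FG} and D.~Thurston \cite{DThurston}. The positivity of traces in the shear coordinates of an ideal triangulation is well known \cite{FG}, and we adapt it to the spiralling triangulations of W.~Thurston and Bonahon \cite{Thurston,Bonahon}. The idea that the coefficient of a basis element can be read in a chart adapted to that element belongs to the theory of theta functions \cite{GHKK}, which is related to bracelets in \cite{MandelQin}. We prove the version we need directly. In doing so we use the behavior of the extreme terms of a trace under fractional Dehn twists, following Charles--March\'e \cite{CM}.

{\bf Organization.}

Section \ref{sec:prelim} sets up the algebra of traces, expands its elements in coordinates attached to a pants decomposition, and shows how to read their coefficients in these expansions. Section \ref{sec:proof} contains the proofs of Theorems \ref{thm:main} and \ref{thm:all}. In Section \ref{sec:explicit} we deduce Theorems \ref{thm:homology} and \ref{thm:chains} and compare the results with known identities.

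\section{Setup, notation and preliminaries}\label{sec:prelim}

The surface $X$ and the lift $j$ are fixed from now on. Let $\T\cong\R^{2N}$ be the Teichm\"uller space of marked hyperbolic structures on $\Sigma$ with the same boundary lengths as $X$, a cusp having length $0$. The lift extends continuously to a lift $j_Y$ for each $Y\in\T$. Traces do not vanish, so their signs do not depend on $Y$, and $j_Y\in\RR$. We write $F(Y)$ for $F(j_Y)$. Thus
$$
t_\alpha(Y)=2\cosh(\ell_Y(\alpha)/2)\quad\mbox{and}\quad T_m(Y)=\prod_{\gamma\in m}2\cosh(m_\gamma\ell_Y(\gamma)/2).
$$

\subsection{Multicurves, traces and lengths}

The {\it components} of a multicurve $m$ are the weighted curves $m_\gamma\gamma$, and there are at most $N$ of them. The number of curves of length at most $L$ is bounded by a polynomial in $L$ \cite{BirmanSeries}, and hence so is the number of multicurves.

Let $\A$ be the real algebra of functions on $\RR$ generated by the $t_\alpha$ for $\alpha\in\pi_1(\Sigma)$.

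\begin{lemma}\label{lem:span}
The $T_m$ span $\A$. If $X$ is closed or has only cusps, every product of traces is an integer combination of them. As an algebra, $\A$ is generated by the $t_\gamma$ for finitely many curves $\gamma$.
\end{lemma}

\begin{proof}
By resolving crossings with the relation $\tr(A)\tr(B)=\tr(AB)+\tr(AB^{-1})$, one writes any product of traces as an integer combination of products of traces of disjoint simple loops (see for instance \cite[Theorem 1.1]{CM}). Peripheral loops have constant real trace on $\RR$, equal to $\pm2$ for a cusp. For $k\geq1$, $\tr(A^k)$ is a monic integer polynomial of degree $k$ in $\tr(A)$. This proves the first two statements. The third follows because the algebra of traces of a finitely generated group is finitely generated \cite[Proposition 1.4.1]{CullerShalen}.
\end{proof}

Let $\ML\cong\R^{2N}$ be the space of measured laminations with compact support in the interior of $\Sigma$. W.~Thurston \cite[Theorem 5.1]{Thurston} showed that, for a complete surface of finite area, $\mu\mapsto d\log\ell(\mu)$ embeds projective lamination space in the cotangent space of Teichm\"uller space as the boundary of a convex neighborhood of the origin. We need two consequences.

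\begin{lemma}\label{lem:thurston}
(a) For every non-zero vector $v$ tangent to $\T$ at $X$, there is a curve $\gamma$ with $dt_\gamma(v)>0$.

(b) There are $Y_1,\dots,Y_s\in\T$ and $\theta_0<1$ such that $\min_i\ell_{Y_i}(m)\leq\theta_0\,\ell_X(m)$ for all multicurves $m$.
\end{lemma}

\begin{proof}
Consider the homogeneous map $\ML\to T_X^*\T$ given by $\mu\mapsto d\ell(\mu)$. If $X$ has no boundary geodesics, it is continuous and injective by Thurston's theorem. Otherwise we apply that theorem to the double of $X$ along its boundary geodesics $\beta_i$. Continuity is then immediate. If $\mu$ and $\mu'$ have the same image, then on the Teichm\"uller space of the double we have $d\ell(\mu)-d\ell(\mu')=\sum c_i\,d\ell(\beta_i)$ for some $c_i\in\R$. The laminations $\mu+\sum_{c_i<0}|c_i|\beta_i$ and $\mu'+\sum_{c_i>0}c_i\beta_i$ are therefore equal, and so $\mu=\mu'$.

By invariance of domain the image is an open cone containing the origin, so the map is a bijection. Statement (a) follows, because multiples of multicurves are dense in $\ML$. For (b), note that $d\ell(\mu)\neq0$ when $\mu\neq0$, so that $\ell_Y(\mu)<\ell_X(\mu)$ for some $Y$. We conclude by continuity of length and compactness of projective lamination space.
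\end{proof}

\subsection{Positive expansions}

Fix a pants decomposition $P=\{\gamma_1,\dots,\gamma_N\}$. We will use Fenchel--Nielsen coordinates for $P$, with a particular choice of origin for the twists.

{\it Coordinates}

Put $l_i=\ell(\gamma_i)/2$. Cut each pair of pants into two ideal triangles, each of which has one spike spiralling to each cuff (or going out the cusp). The directions of spiralling are fixed once and for all. We call the sides of the triangles {\it leaves}, and the three points where a triangle touches its inscribed circle its {\it contact points}. The shear along a leaf is the signed distance between its two contact points. The shears of the two leaves that go to a cuff add up to plus or minus the length of that cuff. Hence each shear has the form
\begin{equation}\label{eq:shear}
s=\pm l\pm l'\pm l''
\end{equation}
with fixed signs, where $l,l',l''$ are the half-lengths of the three cuffs. Each of these is one of the $l_i$ or is constant on $\T$.

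On each side of $\gamma_i$, choose one of the two spikes spiralling to it. The horocyclic arc which crosses this spike between two contact points has length $1$. Continue this horocycle until it lands on $\gamma_i$, and call the landing point the {\it marked point} of that side. The horocycle crosses the two spikes alternately, along arcs of lengths $1,e^{\pm s},e^{-2l_i},e^{\pm s-2l_i},\dots$, where $s$ is one of the shears. Its total length is
\begin{equation}\label{eq:horo}
h=(1+e^{\pm s})\sum_{k\geq0}e^{-2kl_i}.
\end{equation}

Let $\tau_i$ be the signed distance, measured to the left when crossing $\gamma_i$, from the marked point of the side one leaves to that of the side one enters. It does not depend on the direction of crossing. It is defined modulo $2l_i$, and we choose a continuous determination on $\T$. Up to sign, $\tau_i$ differs from the usual twist parameter by an analytic function of the lengths. Therefore
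$$
x=(l_1,\dots,l_N,\tau_1,\dots,\tau_N)\in\Omega=(0,\infty)^N\times\R^N
$$
is a system of global analytic coordinates on $\T$.

\begin{definition}
A {\it series} is a function on $\Omega$ of the form
$$
F(x)=\sum_{\nu\in(\frac12\Z)^{2N}}F_\nu\,e^{\nu\cdot x}
$$
where the sum converges absolutely on $\Omega$. Its {\it exponents} are the $\nu$ with $F_\nu\neq0$. It is {\it positive} if $F_\nu\geq0$ for all $\nu$.
\end{definition}

A series converges locally uniformly on $\Omega+\sqrt{-1}\,\R^{2N}$, and it is a Fourier series in the imaginary directions. In particular it can be differentiated term by term, and the function determines the coefficients. Sums and products of positive series are positive series. By \eqref{eq:shear} and \eqref{eq:horo}, both $e^{\pm s/2}$ and $h$ are positive series.

\begin{proposition}\label{prop:positive}
For each closed geodesic $\alpha$, the function $t_\alpha$ is a positive series. Consequently each $T_m$ is a positive series, and each element of $\A$ is a series.
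\end{proposition}

\begin{proof}
Identify the unit tangent bundle of the upper half-plane with $\PSL_2(\R)$, so that the identity is the vector at $\sqrt{-1}$ pointing to the right. Set
$$
D(s)=\begin{pmatrix}e^{s/2}&0\\0&e^{-s/2}\end{pmatrix},\qquad
L(h)=\begin{pmatrix}1&h\\0&1\end{pmatrix},\qquad
R(h)=\begin{pmatrix}1&0\\h&1\end{pmatrix}.
$$
Right multiplication by $D(s)$ slides a vector a distance $s$ to its left, along the geodesic orthogonal to it. Right multiplication by $L(h)$ or $R(h)$ moves it a distance $h$ forwards, along the horocycle centered at the left or right endpoint of that geodesic.

Consider an essential arc in a pair of pants whose endpoints are marked points. In the universal cover of the pair of pants, it joins distinct boundary lines $b$ and $b'$. We move the inward normal vector at its initial point to the outward normal vector at its final point, as follows. The leaves which are asymptotic to $b$ and close enough to $b$ separate $b$ from $b'$. Slide along $b$ by a multiple of the cuff length, and follow the horocycle \eqref{eq:horo} from $b$ to one of these leaves. The end of the path, near $b'$, is chosen in the same way. Between the two leaves so chosen there are finitely many triangles. We cross each of them along a horocyclic arc of length $1$ joining two contact points, and on each leaf we slide by the shear.

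The resulting {\it arc matrix} $M\in\SL_2(\R)$ is a product of matrices $D(2kl_i)$ with $k\in\Z$, matrices $D(\pm s)$, and matrices $L$ or $R$ with argument $1$ or $h$. The pattern of this product is topological, so it is the same on all of $\T$. Hence the entries of $M$ are positive series in $l_1,\dots,l_N$.

If $\alpha$ crosses $P$, cut it along $P$ and slide the endpoints of the resulting arcs to marked points. Up to sign and conjugation, its holonomy is
\begin{equation}\label{eq:product}
M_1D_1M_2D_2\cdots M_rD_r,
\end{equation}
where the $M_a$ are arc matrices, and a crossing of $\gamma_i$ contributes $D_a=D(\tau_i+2kl_i)$ for some $k\in\Z$. The trace of this product is a positive series, and it equals $t_\alpha$. If $\alpha$ lies in the interior of a pair of pants, it crosses finitely many leaves and its holonomy is a product of matrices $D(\pm s)$, $L(1)$ and $R(1)$. Finally, if $\alpha=\gamma_i^k$ then $t_\alpha=e^{kl_i}+e^{-kl_i}$, and if $\alpha$ is peripheral then $t_\alpha$ is a positive constant.
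\end{proof}

{\it Extreme terms}

Let $w=k\gamma$ be a weighted curve with $\gamma\notin P$. Then $T_w$ is the trace of the product \eqref{eq:product} for $\alpha=\gamma^k$. Let $U_w$ be the product of the upper left entries of all the factors, and $V_w$ the product of their lower right entries. Sliding the endpoints of the arcs differently only moves diagonal matrices from one factor to the next, and this does not change $U_w$ or $V_w$. Reversing a vector is right multiplication by $J=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$, so reversing an arc replaces $M$ by $J^{-1}M^{-1}J$, which is its transpose. Thus the diagonal entries of an arc matrix do not depend on the orientation of the arc.

For a multicurve $m$ with no curve in $P$, let $U_m$ and $V_m$ be the products of the $U_w$ and of the $V_w$ over its components. We write $i(m,\gamma_i)$ for the geometric intersection number, counted with weights.

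\begin{lemma}\label{lem:extreme}
Let $w$ be a weighted curve and $m,m'$ multicurves, none of them having a curve in $P$.
\begin{enumerate}
\item[(a)] The series $U_w$, $V_w$, $T_w-U_w-V_w$ and $U_wV_w-1$ are positive.
\item[(b)] The $\tau_i$-coordinate of every exponent of $U_m$ is $i(m,\gamma_i)/2$, and that of every exponent of $V_m$ is $-i(m,\gamma_i)/2$.
\item[(c)] If $m\neq m'$ and $i(m,\gamma_i)=i(m',\gamma_i)$ for all $i$, then $U_m=e^{\kappa_1l_1+\dots+\kappa_Nl_N}\,U_{m'}$ for a non-zero $\kappa\in\Z^N$ such that $\kappa_i=0$ whenever $i(m,\gamma_i)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The trace of \eqref{eq:product} is a sum of products of entries, and $U_w$ and $V_w$ are two of these products. Each factor $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ satisfies $ad=1+bc$. This proves (a). Statement (b) holds because the twists only appear in the $D_a$.

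For (c), replace weights by parallel copies, which does not change $U_m$, and put both multicurves in Dehn's normal form (see for instance \cite[Section 2]{CM}). The arcs in each pair of pants are determined by the intersection numbers, so we can use the same arc matrices, up to transposition, for $m$ and $m'$. The two multicurves only differ in how the strands are joined across an annulus around each $\gamma_i$ that they meet, and this is recorded by an integer twisting number. Raising this number by one joins each strand to the next endpoint on its left. Taken together, the strands then make exactly one more turn around $\gamma_i$. Hence the sum of the integers $k$ in the matrices $D(\tau_i+2kl_i)$ increases by one, and the product of the upper left entries is multiplied by $e^{l_i}$. So $\kappa$ is the difference of the twisting numbers, and it is non-zero because $m\neq m'$.
\end{proof}

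\subsection{Reading off coefficients}

We say that $P$ {\it contains} a multicurve $m$ if $m=\sum m_i\gamma_i$ with $m_i\geq0$. In that case we put
$$
\nu(m)=(m_1,\dots,m_N,0,\dots,0),\quad\mbox{so that}\quad\nu(m)\cdot x=\ell(m)/2.
$$
Every multicurve is contained in some pants decomposition, and the empty one is contained in all of them.

\begin{proposition}\label{prop:coefficient}
Let $F=\sum c(m')T_{m'}$ be a finite linear combination. If $P$ contains $m$, then in the coordinates of $P$ we have
$$
c(m)=F_{\nu(m)}.
$$
In particular, the $T_m$ form a basis of $\A$, and $\langle F\rangle$ is the constant term of $F$ in the coordinates of any pants decomposition.
\end{proposition}

\begin{proof}
We have to show that the coefficient of $e^{\nu(m)\cdot x}$ in $T_{m'}$ is $1$ if $m'=m$ and is $0$ otherwise. If $P$ contains $m'$, then $T_{m'}$ is the product of the $e^{m'_il_i}+e^{-m'_il_i}$ over the $i$ with $m_i'>0$, and this is clear.

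Otherwise, let $m''\neq0$ be the sum of the components of $m'$ whose curves are not in $P$, and let $I$ be the set of indices $i$ such that $\gamma_i$ crosses $m''$. Then $T_{m'}$ is the product of $T_{m''}$ and of a finite series in the variables $l_i$, $i\notin I$. It is therefore enough to prove the following.

\underline{Claim:} No exponent $\nu$ of $T_{m''}$ has all of its $\tau$-coordinates equal to zero and its $l_i$-coordinate non-negative for every $i\in I$.

Suppose that $\nu$ is such an exponent, with coefficient $c>0$. The curves of $m''$ and the $\gamma_i$ for $i\notin I$ are distinct and disjoint. So there is a sequence in $\T$ along which $l_i=1$ for $i\notin I$, while the length of $m''$ tends to $0$. All limits below are taken along this sequence.

The function $T_{m''}$ remains bounded, and by positivity so does $c\,e^{\nu\cdot x}$. By the collar lemma \cite[Chapter 4]{Buser}, $l_i\to\infty$ for $i\in I$. Hence the $l_i$-coordinate of $\nu$ vanishes for all $i\in I$, and $c\,e^{\nu\cdot x}$ is a positive constant along the sequence. We will show that it tends to $0$.

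Let $w$ be a component of $m''$. By Lemma \ref{lem:extreme}(a),
$$
2\leq2\sqrt{U_wV_w}\leq U_w+V_w\leq T_w\longrightarrow2.
$$
So $U_w\to1$, $V_w\to1$ and $T_w-U_w-V_w\to0$. Multiplying over the components gives
$$
T_{m''}=\sum U_{m^+}V_{m^-}+E,
$$
where the sum is over the ways of distributing the components of $m''$ between two multicurves $m^+$ and $m^-$, and $E$ is a positive series which tends to $0$.

By Lemma \ref{lem:extreme}(b), $\nu$ can only be an exponent of $U_{m^+}V_{m^-}$ if $m^+$ and $m^-$ have the same intersection numbers with $P$. These multicurves are different, as they have no common component and are not both empty. Lemma \ref{lem:extreme}(c) then provides a non-zero $\kappa$, supported on $I$, such that
$$
U_{m^+}V_{m^-}=e^{\kappa\cdot l}+e^{\kappa\cdot l}\,(U_{m^-}V_{m^-}-1).
$$
The exponent of the first term is not $\nu$, because $\nu$ vanishes on $I$. The second term is a positive series by Lemma \ref{lem:extreme}(a). It tends to $0$, since $e^{\kappa\cdot l}=U_{m^+}/U_{m^-}\to1$.

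Thus $c\,e^{\nu\cdot x}$ is a term of a positive series which tends to $0$. This contradiction proves the claim and the proposition.
\end{proof}

\section{Proof of the general identity}\label{sec:proof}

In this section $\ell$ means $\ell_X$. Constants may depend on $X$ and on the function $f$ chosen below, but not on $k$, $m$ or $w$.

{\it A function adapted to $X$}

\begin{lemma}\label{lem:f}
There are a finite set of curves $B$ and positive numbers $c_0$ and $c_\gamma$, $\gamma\in B$, such that
$$
f=c_0+\sum_{\gamma\in B}c_\gamma t_\gamma
$$
satisfies $f(X)=1$ and has a critical point at $X$. Moreover, the $t_\gamma$ for $\gamma\in B$ generate $\A$, and their differentials span $T_X^*\T$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:thurston}(a) and compactness of the unit sphere, there is a finite set $B$ such that each non-zero tangent vector at $X$ increases some $t_\gamma$ with $\gamma\in B$. By Lemma \ref{lem:span}, we can enlarge $B$ so that the $t_\gamma$ generate $\A$. The convex cone generated by the $dt_\gamma$ is not contained in a half-space, so it is all of $T_X^*\T$. Write $-\sum_B dt_\gamma=\sum_B c'_\gamma\,dt_\gamma$ with $c'_\gamma\geq0$. Then $1+\sum_B(1+c'_\gamma)t_\gamma$ is critical at $X$, and we divide it by its value there.
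\end{proof}

Expand the powers of $f$ in the basis, and set
$$
f^k=\sum_m a_k(m)\,T_m,\qquad q_k(m)=a_k(m)\,e^{\ell(m)/2},\qquad u_k=q_k(0)=\langle f^k\rangle.
$$
For each $k$, the first sum is finite and is an equality of functions on all of $\RR$.

{\it Random walks}

Let $P$ be a pants decomposition, and let $x_P$ be the coordinates of $X$ with respect to $P$. Since $f$ is a positive series and $f(X)=1$, the numbers $p^P(\nu)=f_\nu\,e^{\nu\cdot x_P}$ define a probability measure. It has finite moments and satisfies $p^P(0)>0$. Its mean is the gradient of $f$ at $x_P$, which is zero.

Let $\Lambda_P\subset(\frac12\Z)^{2N}$ be the group generated by the support of $p^P$. By positivity, this support contains the exponents of all $t_\gamma$ with $\gamma\in B$. By Lemma \ref{lem:f}, $\Lambda_P$ is therefore a lattice of rank $2N$, and it contains the exponents of every element of $\A$. In particular it contains $\nu(m)$ whenever $P$ contains $m$.

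The random walk with steps distributed according to $p^P$ has distribution $p_k^P(\nu)=(f^k)_\nu\,e^{\nu\cdot x_P}$ at time $k$. So Proposition \ref{prop:coefficient} says that
\begin{equation}\label{eq:walk}
q_k(m)=p_k^P(\nu(m))\quad\mbox{whenever $P$ contains $m$.}
\end{equation}
Taking $m=0$, we see that all of these walks have the same return probabilities $u_k$.

\begin{lemma}\label{lem:llt}
The sequence $k^Nu_k$ has a positive limit. For each $P$ there is a constant $C_P$ such that
\begin{equation}\label{eq:gradient}
|p_k^P(\nu)-u_k|\leq C_P\,|\nu|\,k^{-1/2}\,u_k
\end{equation}
for all $\nu\in\Lambda_P$ and $k\geq1$. In particular, $q_k(m)/u_k\to1$ for every multicurve $m$.
\end{lemma}

\begin{proof}
This is the classical local limit theorem \cite[Section 7]{Spitzer}, and we recall the argument. Identify $\Lambda_P$ with $\Z^{2N}$ and let $\varphi$ be the characteristic function of $p^P$. As the support contains $0$ and generates the lattice, $|\varphi|<1$ on $[-\pi,\pi]^{2N}\setminus\{0\}$. As the mean is zero, $\varphi(y)=1-Q(y)+o(|y|^2)$ with $Q$ positive definite. Hence $|\varphi(y)|\leq e^{-c|y|^2}$ on the cube, for some $c>0$. We have
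$$
p_k^P(\nu)=\frac{1}{(2\pi)^{2N}}\int_{[-\pi,\pi]^{2N}}\varphi(y)^k\,e^{-\sqrt{-1}\,\nu\cdot y}\,dy.
$$
Rescaling $y$ by $\sqrt{k}$ gives the limit of $k^Nu_k$. Also, $|p_k^P(\nu)-u_k|\leq|\nu|\int|y|e^{-ck|y|^2}dy$, which is $O(|\nu|k^{-N-1/2})$. As $u_k\geq c_0^k>0$ for all $k$, this gives \eqref{eq:gradient}. The last statement follows from \eqref{eq:walk}.
\end{proof}

For later use, fix $C_0$ such that
\begin{equation}\label{eq:uk}
C_0^{-1}k^{-N}\leq u_k\leq C_0\,k^{-N}\quad\mbox{for all }k\geq1.
\end{equation}
For $F\in\A$, computing the constant term of $f^kF$ in the coordinates of $P$ gives
\begin{equation}\label{eq:pairing}
\langle f^kF\rangle=\sum_\nu F_\nu\,e^{\nu\cdot x_P}\,p_k^P(-\nu).
\end{equation}
Together with \eqref{eq:gradient}, this yields
\begin{equation}\label{eq:concentration}
\left|\frac{\langle f^kF\rangle}{u_k}-F(X)\right|\leq C_P\,k^{-1/2}\sum_\nu|\nu|\,|F_\nu|\,e^{\nu\cdot x_P}.
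\end{equation}

{\it A uniform bound}

In order to sum over $m$, we need a bound on $q_k(m)/u_k$ which is independent of $k$. Lemma \ref{lem:llt} does not suffice, since we have no control on $C_P$ as $P$ varies. We will instead show that the walk can return from $\nu(m)$ to the origin at a polynomial cost, and that this cost can be estimated using a single pants decomposition.

\begin{lemma}\label{lem:bound}
There is a constant $C$ such that $0\leq q_k(m)\leq C\,(1+\ell(m))^{2N^2}u_k$ for all multicurves $m$ and all $k\geq1$.
\end{lemma}

\begin{proof}
The lower bound follows from \eqref{eq:walk}. Let $w$ be a weighted curve and let $P$ contain $w$. Then $T_w=e^{\nu(w)\cdot x}+e^{-\nu(w)\cdot x}$, so \eqref{eq:pairing} and \eqref{eq:walk} give
\begin{equation}\label{eq:rk}
r_k(w):=p_k^P(-\nu(w))=e^{-\ell(w)/2}\langle f^kT_w\rangle-e^{-\ell(w)}q_k(w).
\end{equation}
In particular, $r_k(w)$ does not depend on $P$.

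We estimate $\langle f^kT_w\rangle$ in the coordinates of one pants decomposition $P_0$, the same for all $w$. Write $x_0=x_{P_0}$, and consider the probability measure $\pi_w(\nu)=(T_w)_\nu\,e^{\nu\cdot x_0}/T_w(X)$. Choose $\delta>0$ such that the points $x_0\pm\delta e_i$ lie in $\Omega$, where $e_1,\dots,e_{2N}$ is the standard basis. There is a $K$ such that, on these finitely many surfaces, all curves are at most $K$ times as long as on $X$. By Jensen's inequality,
$$
\exp\Big(\delta\sum_\nu|\nu_i|\,\pi_w(\nu)\Big)\leq\frac{T_w(x_0+\delta e_i)+T_w(x_0-\delta e_i)}{T_w(X)}\leq2e^{K\ell(w)/2}.
$$
So the first absolute moment of $\pi_w$ is $O(1+\ell(w))$, and \eqref{eq:concentration} gives a constant $C_1\geq1$ such that
$$
\langle f^kT_w\rangle\geq T_w(X)\,u_k\left(1-C_1(1+\ell(w))k^{-1/2}\right).
$$
Take $k=\lceil4C_1^2(1+\ell(w))^2\rceil$. As $T_w(X)\geq e^{\ell(w)/2}$ and $q_k(w)\leq1$, equation \eqref{eq:rk} shows that
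$$
r_k(w)\geq\frac{u_k}{2}-e^{-\ell(w)}.
$$
By \eqref{eq:uk}, this is at least a fixed positive multiple of $(1+\ell(w))^{-2N}$ once $\ell(w)$ is large. That leaves out finitely many $w$, and for each of these $r_k(w)>0$ for some $k$, by \eqref{eq:gradient}. We have thus found a constant $c_1\in(0,1]$ and, for every weighted curve $w$, a time $k(w)$ such that
$$
r_{k(w)}(w)\geq c_1(1+\ell(w))^{-2N}.
$$

Now let $m$ have components $w_1,\dots,w_d$, where $d\leq N$, and let $P$ contain $m$. One way for the walk of $P$ to return to the origin is to reach $\nu(m)$ at time $k$, and then to move by $-\nu(w_1),\dots,-\nu(w_d)$ in times $k(w_1),\dots,k(w_d)$. Hence, with $k'=k+\sum_ak(w_a)$,
$$
q_k(m)\prod_{a=1}^dr_{k(w_a)}(w_a)\leq u_{k'}\leq C_0^2\,u_k.
$$
The product is at least $c_1^N(1+\ell(m))^{-2N^2}$, which proves the lemma.
\end{proof}

{\it Passing to the limit}

\begin{proof}[Proof of Theorem \ref{thm:main}]
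Since $\rho$ is dominated, $|t_\gamma(\rho)|\leq2\cosh(\ell_\rho(\gamma)/2)<t_\gamma(X)$ for every curve $\gamma$. Therefore $|f(\rho)|<f(X)=1$. Evaluating the expansion of $f^k$ at $\rho$ gives
$$
\frac{f(\rho)^k}{u_k}=\sum_m\frac{q_k(m)}{u_k}\,T_m(\rho)\,e^{-\ell(m)/2}.
$$
By \eqref{eq:uk}, the left side tends to $0$. On the right side, $q_k(m)/u_k\to1$ for each $m$. We have $|T_m(\rho)|\leq2^Ne^{\theta\ell(m)/2}$, so by Lemma \ref{lem:bound} the term of index $m$ is bounded in absolute value, for all $k$, by
$$
2^NC\,(1+\ell(m))^{2N^2}e^{-(1-\theta)\ell(m)/2}.
$$
This is summable, because the number of multicurves grows polynomially with length. The theorem follows by dominated convergence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:all}]
By Propositions \ref{prop:positive} and \ref{prop:coefficient}, $\langle t_\alpha T_m\rangle$ is the constant term of a positive series. So it only depends on the function $t_\alpha T_m$ on $\T$, and
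$$
0\leq\langle t_\alpha T_m\rangle\leq t_\alpha(Y)\,T_m(Y)\quad\mbox{for all }Y\in\T.
$$
Using the surfaces of Lemma \ref{lem:thurston}(b), we obtain $\langle t_\alpha T_m\rangle\leq C_\alpha\,e^{\theta_0\ell(m)/2}$. Now
$$
\frac{\langle f^kt_\alpha\rangle}{u_k}=\sum_m\frac{q_k(m)}{u_k}\,\langle t_\alpha T_m\rangle\,e^{-\ell(m)/2}.
$$
The left side tends to $t_\alpha(X)$ by \eqref{eq:concentration}, and dominated convergence applies to the right side as before. The statement about integers is part of Lemma \ref{lem:span}.
\end{proof}

\section{The explicit identities and final remarks}\label{sec:explicit}

It remains to choose representations. All the sums below converge absolutely, so their terms can be regrouped freely. For instance, \eqref{eq:simplices} is obtained from Theorem \ref{thm:main} by grouping the multicurves which have the same set of curves, and applying
$$
1+\sum_{k\geq1}z^k\tr(A^k)=\frac{1-z^2}{1-z\tr(A)+z^2}
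$$
with $A=\eps(\gamma)\rho(\gamma)$ and $z=e^{-\ell(\gamma)/2}$.

\subsection{Homology classes and subsurfaces}

Suppose that $X$ is closed or that its boundary consists of an even number of cusps. Let $\bar\Sigma$ be the closed surface obtained by filling in the cusps, and write $\eps(m)=\prod\eps(\gamma)^{m_\gamma}$.

For any lift, the product of the three boundary traces of a hyperbolic pair of pants is negative (see for instance \cite{Goldman}). We multiply these signs over a pants decomposition of $X$. Each interior curve appears twice and $\chi(\Sigma)$ is even, so an even number of cusps have trace $-2$. After multiplying $j$ by a homomorphism to $\{\pm1\}$, we may therefore assume that all cusps have trace $2$. The same computation on a subsurface $S$ then gives
\begin{equation}\label{eq:sign}
\eps(\partial S)=(-1)^{\chi(S)}.
\end{equation}

For each unitary character $\xi$ of $H_1(\bar\Sigma;\Z)$, the representation $\rho={\rm diag}(\xi,\xi^{-1})$ lies in $\RR$ and is dominated by $X$. The number $T_m(\rho)$ is $\eps(m)$ times the sum of $\xi([m])$ over all orientations of $m$. So Theorem \ref{thm:main} says that an absolutely convergent Fourier series in $\xi$ vanishes identically. Its coefficients vanish as well, that is,
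\begin{equation}\label{eq:fourier}
\sum_{[m]=h}\eps(m)\,e^{-\ell(m)/2}=0\quad\mbox{for all }h\in H_1(\bar\Sigma;\Z),
\end{equation}
where the sum is over oriented multicurves.

\begin{proof}[Proof of Theorem \ref{thm:homology}]
By \eqref{eq:fourier}, it suffices to show that $(-1)^{|m|}\eps(m)$ only depends on the homology class of $m$. This is the usual correspondence between lifts and spin structures. The double cover $j(\pi_1(\Sigma))\backslash\SL_2(\R)\to T^1X$ defines a homomorphism $H_1(T^1X;\Z/2)\to\{\pm1\}$. It sends the class $z$ of the fiber to $-1$, and the tangent lift $\vec\gamma$ of a closed geodesic $\gamma$ to $\eps(\gamma)$. Johnson \cite[Theorem 1A]{Johnson} proved that, for disjoint simple loops $\alpha_1,\dots,\alpha_r$, the class $\vec\alpha_1+\dots+\vec\alpha_r+rz$ only depends on the class of $\alpha_1+\dots+\alpha_r$ in $H_1(X;\Z/2)$. Apply this to $m$, with weights replaced by parallel copies. The image of Johnson's class is then $(-1)^{|m|}\eps(m)$.
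\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:chains}]
An oriented multicurve $m$ is null-homologous in $\bar\Sigma$ exactly when there is a locally constant integer function $H$ on its complement which jumps by $m_\gamma$ from the right to the left of each curve $\gamma$. This function is unique if we require that $\min H=0$. The closures of the sets $\{H\geq k\}$, for $1\leq k\leq\max H$, form a nested family of subsurfaces, possibly with repetitions. Their oriented boundaries add up to $m$ without cancellation.

Conversely, the boundaries of nested subsurfaces do not cross, and they induce the same orientation on any curve that they share. So every finite nested family arises from exactly one $m$, with $H$ the sum of the indicator functions of its members.

By \eqref{eq:sign}, $\eps(m)e^{-\ell(m)/2}$ is the product over the family of the numbers $(-1)^{\chi(S)}e^{-\ell(\partial S)/2}$. We take $h=0$ in \eqref{eq:fourier}, and sum the geometric series over the number of repetitions of each subsurface. This gives the first identity.

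If $\chi(\Sigma)=-2$, every subsurface has Euler characteristic $-1$ and no subsurface strictly contains another. The identity becomes
\begin{equation}\label{eq:halves}
\sum_S\frac{1}{1+e^{\ell(\partial S)/2}}=1.
\end{equation}
In genus two, $S$ is either a one-holed torus or a pair of pants bounded by three non-separating curves. Pairing each $S$ with its complement gives \eqref{eq:genus2}.
\end{proof}

\begin{remark}
For closed surfaces, Theorems \ref{thm:homology} and \ref{thm:chains} also hold for quasi-Fuchsian groups, with lengths replaced by their analytic continuations. Indeed, on a compact subset of quasi-Fuchsian space, the real part of the complex length is bounded below by a fixed multiple of $\ell_X$. The sums over oriented multicurves are therefore holomorphic. They vanish on the Fuchsian locus, which is totally real of maximal dimension, and hence everywhere.
\end{remark}

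\subsection{Relationship to earlier identities}

{\it McShane type identities}

Let $X$ be a one cusped torus, with standard generators $a$ and $b$, so that $\tr j([a,b])=-2$. Send $a$ and $b$ to the unit quaternions ${\bf i},{\bf j}\in\SU(2)$. The commutator is sent to $-1$, so this representation lies in $\RR$. Every curve has trace $0$, so the factor in \eqref{eq:simplices} is
$$
\tanh(\ell(\gamma)/2)-1=\frac{-2}{1+e^{\ell(\gamma)}}.
$$
No two curves are disjoint, and we obtain \eqref{eq:mcshane}.

Next let $X$ be a torus with one boundary geodesic of length $L$, and put $\mu=2-2\cosh(L/2)$. Consider six representations for which the traces of $(a,b,ab)$ are the permutations of $(\pm\sqrt\mu,0,0)$. They lie in $\RR$ and give every curve the trace $0$ or $\pm\sqrt\mu$. They are dominated by $X$ provided that all curves are longer than $L/2$. In that range, averaging \eqref{eq:simplices} over them gives
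$$
\sum_\gamma\left(1-\frac{3t_\gamma^2-2\mu}{3(t_\gamma^2-\mu)}\sqrt{1-\frac{4}{t_\gamma^2}}\right)=1,\qquad t_\gamma=2\cosh(\ell(\gamma)/2).
$$
This is the identity of Hu--Tan--Zhang \cite{HTZ}, who prove it for a larger set of characters.

The surfaces to which \eqref{eq:halves} applies are the sphere with four cusps, the torus with two cusps and the closed surface of genus two. In the first two cases, fix a cusp. Exactly one subsurface in each complementary pair contains it, and that subsurface is a pair of pants. So \eqref{eq:halves} is McShane's identity \cite{McShane} for that cusp. Equation \eqref{eq:genus2} says that the same formula remains true when there is no cusp. It is different from the genus two identity of \cite{McShane2,TWZ}, which is a sum of arctangents over pairs consisting of a separating and a non-separating curve.

We do not claim that Theorem \ref{thm:main} contains all known identities. In particular, we have not derived from it the general identities of \cite{Mirzakhani}, \cite{LuoTan} or \cite{Parlier}.

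{\it Volumes}

The terms in Theorem \ref{thm:chains} only depend on the lengths of disjoint curves, so Mirzakhani's integration formula \cite{Mirzakhani} applies to them. In genus two this gives an independent check. With orbifold normalizations, the Weil--Petersson volume of the moduli space of one-holed tori with boundary length $x$ is $(x^2+4\pi^2)/48$. The two types of multicurves in \eqref{eq:genus2} have symmetry factors $2$ and $12$. Integrating twice \eqref{eq:genus2}, we find that the volume of the moduli space in genus two is
$$
\frac12\int_0^\infty\frac{2x}{1+e^{x/2}}\left(\frac{x^2+4\pi^2}{48}\right)^2dx+\frac1{12}\int_{(0,\infty)^3}\frac{2xyz\,dx\,dy\,dz}{1+e^{(x+y+z)/2}}=\frac{407\pi^6}{45360}+\frac{496\pi^6}{45360}.
$$
The sum is $43\pi^6/2160$, which is the known value.

{\it Final remarks}

Theorems \ref{thm:main} and \ref{thm:all} describe the same object. The formal sum $\sum e^{-\ell_X(m)/2}T_m$ behaves like a Dirac mass at $X$: it reproduces the value at $X$ when paired with a trace function, and it vanishes at the dominated representations. Statements of this kind can be formulated whenever there is a canonical positive basis, and it is natural to ask whether they hold for Hitchin components and for the cluster varieties of \cite{GHKK}.

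Finally, the terms of \eqref{eq:halves} are positive, so they define a probability measure on the halves of a genus two surface. In the presence of a cusp, this measure describes the behavior of a random geodesic leaving that cusp. We do not know a comparable description on the closed surface.

\end{document}
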